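\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{deff}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\re}{\operatorname{Re}}

\title[Instability of $AdS_3$]{Turbulent instability of $AdS_3$ for the Einstein-scalar field system with $U(1)$ isometry group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that 2+1 dimensional anti-de Sitter space is unstable in every Sobolev space $H^s$, $s>1$, for the circularly symmetric Einstein-scalar field system with reflecting boundary conditions. This was predicted numerically by Bizo\'n and Ja{\l}mu\.zna. We reduce the system to a first order equation on a circle, give energy estimates, and show that wave packets follow null rays for a long time. We then construct data of frequency $k$ and of any mass $M$ below the black hole threshold, for which almost all the energy moves to frequencies above $k^{1+\kappa}$ within the time $M^{-1}\log k$. This time scale is optimal. Finally, we show that arbitrarily small data produce arbitrarily large curvature on the axis.
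\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction and previous results}
Consider a 2+1 dimensional Lorentzian metric $g$ and a real function $\phi$ solving
\begin{equation}\label{ES}
\begin{cases}
R_{\mu\nu}=-2g_{\mu\nu}+\partial_\mu\phi\,\partial_\nu\phi,\\
\Box_g\phi=0.
\end{cases}
\end{equation}
These are the Einstein equations with cosmological constant $-1$, coupled to a massless scalar field. Their ground state is the anti-de Sitter space $AdS_3$. Its conformal boundary is timelike, and under a reflecting boundary condition perturbations cannot disperse.

Dafermos and Holzegel \cite{DH} conjectured that this confinement makes anti-de Sitter space unstable. In 3+1 dimensions, Bizo\'n and Rostworowski \cite{BR} observed numerically that a small scalar field moves its energy to high frequencies until a black hole forms. Moschidis proved black hole formation for null dust with an inner mirror \cite{M1} and for massless Vlasov matter \cite{M2}, from data that are small in a scale invariant norm of low regularity. Kehle and Moschidis \cite{KM} established weakly turbulent dynamics on Schwarzschild-AdS backgrounds. They point out in \cite[Section 1.4.1]{KM} that turbulent perturbations of anti-de Sitter space which are small in a high regularity class had not been constructed for any matter model.

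In 2+1 dimensions the question is of a different kind, because black holes have mass at least $1$ \cite{BTZ}. From their simulations, Bizo\'n and Ja{\l}mu\.zna \cite{BJ} made two predictions for circularly symmetric solutions of \eqref{ES}. The first is that solutions of mass $M<1$ are globally regular. The second is that $AdS_3$ is nevertheless unstable in $H^s$ for $s>1$, through a cascade of energy. Cicortas \cite{Ci} recently proved the first prediction, and records the second as expected. Here we prove the second.

We start from an idea in the work of Chen and Zhou \cite{CZ} on the Einstein-Klein-Gordon system with $U(1)\times\mathbb R$ symmetry, which builds on Andersson, Gudapati and Szeftel \cite{AGS}. In 2+1 dimensions the conserved energy bounds the metric pointwise, and the Jacobian of the null coordinates is governed by the energy flux across null rays \cite[Proposition 3.2, Lemmas 4.1 and 4.2]{CZ}. In their setting the total flux is finite, so the Jacobian is bounded. In ours a ray is reflected forever and meets the same energy again and again. We use the energy to control the geometry up to a factor $e^{CMt}$, however concentrated the solution becomes. We then use the sign of the flux to show that the Jacobian degenerates exponentially just behind a wave packet.

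That crossing null shells exchange energy goes back to Dray and 't~Hooft \cite{DtH}. In anti-de Sitter space the effect was studied perturbatively in \cite{DFLY}, and the use of a leading beam to feed a trailing one is the mechanism of \cite{M1,M2}. A scalar field in 2+1 dimensions, unlike those matter models, is not carried by geodesics and obeys no Huygens principle. Moreover, for data small in $H^s$ with $s$ large, the number of reflections is a large power of the frequency. The main new step is a localization estimate whose error does not grow with the number of reflections, but only with $Mt$ (Proposition \ref{loc}).

\subsection{The 2+1 dimensional spacetime with $U(1)$ isometry group}
We write the metric as
\begin{equation}\label{metric}
g=\frac{1}{\cos^2\frac x2}\Big(\frac{-c^2dt^2+dx^2}{4A}+\sin^2\tfrac x2\,d\theta^2\Big),\qquad A=1-m\cos^2\tfrac x2,
\end{equation}
where $0\le x<\pi$ and $c,m,\phi$ depend on $(t,x)$. The radius function is $r=\tan\frac x2$, the axis is $x=0$ and the conformal boundary is $x=\pi$. Regularity on the axis requires $m(t,0)=0$, and we normalize the time by $c(t,\pi)=1$. The total mass is $M=m(t,\pi)$, and the reflecting condition is $\phi(t,\pi)=0$. The space $AdS_3$ is given by $m=\phi=0$, $c=1$. This is the setting of \cite{BJ}, except that our coordinates $t,x$ are doubled and our time is normalized at infinity.

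\subsection{The Cauchy data}
Put $\Phi=\phi_x$ and $\Pi=\phi_t/c$. We extend $\phi,\Pi,m,c$ as even functions to the circle $\T=\mathbb R/2\pi\mathbb Z$, which we identify with $(-\pi,\pi]$.

\begin{deff}
A Cauchy data set is a pair $(\phi,\Pi)$ of smooth, real, even functions on $\T$ which vanish at $x=\pi$. We encode it in the function
\begin{equation}\label{w}
w=|r|^{1/2}(\Pi-\Phi).
\end{equation}
\end{deff}

The constraint equations determine $m$ and $c$ from $w$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\T,dx)$. In the variable $w$, the normal modes of $AdS_3$ form an orthonormal basis $e_j$, $j\in\mathbb Z\setminus\{0\}$, where $e_{\pm j}$ has frequency $j$ (Lemma \ref{modes}). With $w_j=\langle w,e_j\rangle$, the mode energies and Sobolev norms are
\[
\E_j=|w_j|^2+|w_{-j}|^2,\qquad \|w\|_\sigma^2=\sum_{j\ge1}j^{2\sigma}\E_j,\qquad \|(\phi,\Pi)\|_{H^s}=\|w\|_{s-1}.
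\]
Equivalently, $\|(\phi,\Pi)\|_{H^s}^2=2\|\mathcal L^{s/2}\phi\|^2+2\|\mathcal L^{(s-1)/2}\Pi\|^2$, with norms taken in $L^2((0,\pi),r\,dx)$ and $\mathcal L=-r^{-1}\partial_x r\partial_x$. Thus $H^1$ is the energy space.

Throughout we fix $M_0\in(0,1)$. Constants, including those implied by $\lesssim$, $\approx$ and $O(\cdot)$, may depend on $M_0$ and on the order of differentiation. They never depend on the mass $M\le M_0$, the time, or the frequency $k$.

\subsection{The problem of instability}
We first state an upper bound for the growth. The absence of singularities is due to Cicortas \cite{Ci}, for characteristic data. We give a short independent proof because we need the rate.

\begin{theorem}\label{thmA}
Every Cauchy data set of mass $M\le M_0$ gives rise to a unique smooth solution of \eqref{ES} of the form \eqref{metric}, defined for all $t\in\mathbb R$. The mass is conserved, $\|w(t)\|^2\approx M$, and for each integer $n\ge1$
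\begin{equation}\label{upper}
\|w(t)\|_n\le e^{C_nM|t|}\|w(0)\|_n .
\end{equation}
\end{theorem}

Our main result gives open cones of data, with vertex at $AdS_3$, for which nearly all the energy cascades.

\begin{theorem}\label{thmB}
There are $\kappa>0$ and $k_0$, depending only on $M_0$, with the following property. For each integer $k\ge k_0$ there is a real combination $W_k$ of the modes $k/2\le|j|\le k$, with $\frac12\le\|W_k\|\le2$, such that every solution of mass $M\le M_0$ with
\[
\|\varepsilon^{-1}w(0)-W_k\|\le k^{-1/8}\quad\text{for some }\varepsilon>0
\]
satisfies, at some time $0<T\le M^{-1}\log k$,
\begin{equation}\label{cascade}
\sum_{j\le k^{1+\kappa}}\E_j(T)\le k^{-\kappa}\sum_{j\ge1}\E_j(T).
\end{equation}
\end{theorem}

The amplitude $\varepsilon$ may be arbitrarily small, independently of $k$. This yields the instability, even with a loss of derivatives. In the next two theorems we take $M_0=\frac12$.

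\begin{theorem}\label{thmC}
Let $s>1$ and $s\le s'<s+\kappa(s-1)$. There are global smooth solutions, of masses $M_k\to0$, and times $0<t_k\le C_sM_k^{-1}\log M_k^{-1}$, such that
\[
\|(\phi^{(k)},\Pi^{(k)})(0)\|_{H^{s'}}\to0,\qquad \|(\phi^{(k)},\Pi^{(k)})(t_k)\|_{H^s}\to\infty .
\]
\end{theorem}

The growth is also seen by a scalar invariant. An $H^s$ norm with $s>2$ controls the deviation of the scalar curvature $R_g$ on the axis from its anti-de Sitter value $-6$, by \eqref{scal} and \eqref{sup} below.

\begin{theorem}\label{thmD}
There are $s_0>2$ and global smooth solutions whose data tend to zero in $H^{s_0}$, while $\sup_{t\ge0}|R_g(t,0)|\to\infty$.
\end{theorem}

\begin{remark}
The range $s>1$ is optimal, since the mass controls the $H^1$ norm. The time scale is optimal too: for the data $\varepsilon W_k$, \eqref{upper} and \eqref{cascade} force $T\gtrsim M^{-1}\log k$.
\end{remark}

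\begin{remark}
As in the work \cite{CKSTT} on the cubic Schr\"odinger equation, the growth is arbitrarily large but takes place in finite time. The simulations of \cite{BJ} suggest in addition that a single solution may keep growing as $t\to\infty$. We do not prove this. Nor do we obtain growth in a fixed $H^s$ from data tending to zero in $C^\infty$.
\end{remark}

Section 2 reduces \eqref{ES} to an equation on $\T$. Section 3 contains the energy estimates and the proof of Theorem \ref{thmA}. Section 4 treats null rays and wave packets. Theorems \ref{thmB} and \ref{thmC} are proved in Section 5, and Theorem \ref{thmD} in Section 6.

\section{Reduction to a first order equation on the circle}

For the metric \eqref{metric}, the system \eqref{ES} reads as follows, see \cite{BJ}:
\begin{gather}
\Phi_t=(c\Pi)_x,\qquad \Pi_t=r^{-1}(rc\Phi)_x,\label{wave}\\
m_x=2rA(\Phi^2+\Pi^2),\qquad (\log c)_x=\frac{m\sin x}{2A},\label{con}\\
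m_t=4rAc\,\Phi\Pi.\label{mom}
\end{gather}
The angular Einstein equation follows from these by the Bianchi identity. Define
\[
\R f(x)=f(-x),\qquad Jf=-f_x+\frac{\R f}{2\sin x}.
\]
Let $\D$ be the space of functions $|\sin x|^{1/2}u(x)$ on $(-\pi,\pi]$, where $u\in C^\infty(\mathbb R;\mathbb C)$ and $u(x+2\pi)=-u(x)$. For the function \eqref{w} we have
\[
u=\frac{\Pi-\Phi}{\sqrt2\cos\frac x2}.
\]
Splitting $u$ into even and odd parts and setting $\phi=-\int_x^\pi\Phi$, we see that Cauchy data sets correspond exactly to real elements of $\D$. Since $r_x/r=1/\sin x$, equations \eqref{wave} and \eqref{con} become
\begin{gather}
w_t=J(cw),\label{main}\\
m_x=A\rho,\quad m(0)=0,\qquad (\log c)_x=\frac{m\sin x}{2A},\quad c(\pi)=1,\label{mc}
\end{gather}
where $\rho=\sin x\,(u^2+(\R u)^2)$. The function $\rho$ is smooth and odd on $\T$, and equals $w^2+(\R w)^2$ on $[0,\pi]$. Proposition \ref{cons} will show that \eqref{mom} follows from \eqref{main} and \eqref{mc}. Outgoing waves live on $x>0$ and ingoing waves on $x<0$. The trace of \eqref{ES} gives
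\begin{equation}\label{scal}
R_g(t,0)=-6-4\Pi(t,0)^2=-6-8u(t,0)^2 .
\end{equation}

The operator $J$ is of Dunkl type, and its eigenfunctions are classical Jacobi modes. We derive the facts that we need.

\begin{lemma}
The operator $J$ preserves $\D$, is skew-symmetric on $\D$, and satisfies $J\R=-\R J$. For $a\in C^\infty(\T)$ and $f\in\D$,
\begin{equation}\label{leib}
J(af)=aJf-a_xf-\frac{a-\R a}{2\sin x}\,\R f .
\end{equation}
In particular $[J,e^{ix}]=-ie^{ix}-i\R$, and for real even $a$,
\begin{equation}\label{even}
[a,J]=a_x,\qquad 2\re\langle aJf,f\rangle=\int a_x|f|^2dx .
\end{equation}
\end{lemma}

\begin{proof}
In terms of $u$, the operator acts by $u\mapsto-u_x+(\R u-u\cos x)/(2\sin x)$. The numerator vanishes on $\pi\mathbb Z$, so $J\D\subset\D$. For $f,h\in\D$, the function $f\bar h$ is Lipschitz on $\T$, and $(\bar h\,\R f+f\,\R\bar h)/\sin x$ is bounded and odd. This gives the skew-symmetry. The identities follow directly from the definition of $J$.
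\end{proof}

\begin{lemma}\label{modes}
There is an orthonormal basis $e_j=|\sin x|^{1/2}u_j\in\D$, $j\ne0$, of $L^2(\T)$, with $Je_j=-ije_j$ and $e_{-j}=\bar e_j=\R e_j$. For $j\ge1$,
\begin{equation}\label{rec}
e^{ix}e_j+\frac{\R e_j}{2j+1}=b_je_{j+1},\qquad b_j=\frac{2\sqrt{j(j+1)}}{2j+1},\qquad u_j(0)=\frac{\sqrt j}{2}.
\end{equation}
The functions $u_j$ with $|j|\le N$ span the same space as $e^{i(l-1/2)x}$, $1-N\le l\le N$.
\end{lemma}

\begin{proof}
Take $u_1=\frac12e^{ix/2}$. Then $\|e_1\|=1$ and $Je_1=-ie_1$. Given $e_j$, let $f=e^{ix}e_j+\R e_j/(2j+1)$. From $J\R e_j=ij\R e_j$ and the formula for $[J,e^{ix}]$ we get $Jf=-i(j+1)f$. Hence $f\perp\R e_j$, and $\|f\|^2=1-(2j+1)^{-2}=b_j^2$. We set $e_{j+1}=f/b_j$. Evaluation at $0$ gives $u_{j+1}(0)=\sqrt{(j+1)/j}\,u_j(0)$.

By induction, $u_j$ is a combination with real coefficients of $e^{i(l-1/2)x}$, $1-j\le l\le j$. So $\bar e_j=\R e_j$, and the last assertion follows by counting dimensions. It implies completeness.
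\end{proof}

Let $P_N$ be the projection on the modes $|j|\le N$. For $N=1,2,4,\dots$, let $\Delta_N=P_N-P_{N/2}$.

\begin{lemma}\label{bern}
If $w=P_Nw$, then $\|w\|_{L^\infty}\lesssim N^{1/2}\|w\|$. A function $w$ lies in $\D$ if and only if all the norms $\|w\|_n$ are finite. In that case
\begin{equation}\label{sup}
\|u\|_{L^\infty}\lesssim\sum_NN\|\Delta_Nw\|\lesssim\|w\|^{1/2}\|w\|_2^{1/2}.
\end{equation}
If moreover $w\neq0$, $n\ge1$ and $L=(\|w\|_n/\|w\|)^{1/n}$, then
\begin{equation}\label{rho}
\|\rho\|_{C^l}\lesssim\|w\|^2L^{l+1},\qquad 0\le l\le n-1 .
\end{equation}
\end{lemma}

\begin{proof}
For a smooth function $a$ on $\T$ vanishing at $0$ and $\pi$, Taylor's formula gives
\begin{equation}\label{div}
\|a/\sin x\|_{C^l}\lesssim\|a\|_{C^{l+1}} .
\end{equation}
If $w=P_Nw$, then $|u|^2\sin x$ is a trigonometric polynomial of degree at most $2N$, with $L^1$ norm $\|w\|^2$. Its supremum is therefore $O(N\|w\|^2)$, which is the first claim. By \eqref{div} and Bernstein's inequality, $\|u\|_{C^l}\lesssim N^{l+1}\|w\|$. Dyadic summation gives \eqref{sup}, and shows that $w\in\D$ when all the norms are finite. Conversely, $\|w\|_n=\|J^nw\|<\infty$ on $\D$.

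To prove \eqref{rho}, expand both factors of $u$ in $\rho$ dyadically. The term with frequencies $N\le N'$ is a trigonometric polynomial of degree at most $2N'$. Its $C^l$ norm is thus at most $CN^{1/2}N'^{\,l+1/2}\|\Delta_Nw\|\|\Delta_{N'}w\|$. Since $\|\Delta_Nw\|\lesssim\|w\|\min(1,(L/N)^n)$, we have $\sum_NN^\sigma\|\Delta_Nw\|\lesssim L^\sigma\|w\|$ for $0<\sigma<n$. We apply this with $\sigma=\frac12$ and $\sigma=l+\frac12$.
\end{proof}

In particular, $J^{-1}$ and the resolvents of $J$ preserve $\D$.

\section{Energy estimates}

\subsection{Bounds for the metric and conservation of mass}
The first proposition is the counterpart of \cite[Proposition 3.2]{CZ}.

\begin{proposition}\label{bounds}
For real $w\in\D$, the equations \eqref{mc} define smooth even functions $m,c$ on $\T$, with $A>0$ and $M\le\|w\|^2$. If $M\le M_0$, then
\begin{gather}
0\le m\le M,\qquad 1-M\le A\le1,\qquad 1-M\le c\le1,\qquad \|w\|^2\le\frac{M}{1-M},\label{b1}\\
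\|c_x\|_{L^\infty}+\|c_{xx}\|_{L^1}\lesssim M .\label{b2}
\end{gather}
For two such functions $w,\tilde w$ we have $\|m-\tilde m\|_{L^\infty}+\|c-\tilde c\|_{C^1}\lesssim\|w-\tilde w\|$.
\end{proposition}

\begin{proof}
The equation for $m$ is linear. By uniqueness, its solution is even about $0$ and about $\pi$, hence periodic. We have
\begin{equation}\label{Ax}
A_x=-\rho A\cos^2\tfrac x2+\tfrac12m\sin x .
\end{equation}
On $[0,\pi]$, as long as $A>0$, the function $m$ is nondecreasing, and so $A\ge\exp(-\int_0^x\rho)$. Thus $A>0$ everywhere, $0\le m\le M$ and $1-M\le A\le1$. The bounds on $\|w\|$ follow from $M=\int_\T Aw^2dx$. Also,
\[
0\le-\log c\le\int_0^\pi\frac{M\sin x\,dx}{2(1-M\cos^2\frac x2)}=-\log(1-M).
\]
The estimate \eqref{b2} follows from $c_x=cm\sin x/(2A)$ and $\|m_x\|_{L^1}=2M$. Finally,
\[
(m-\tilde m)_x=-\rho\cos^2\tfrac x2\,(m-\tilde m)+\tilde A(\rho-\tilde\rho)
\]
gives $|m-\tilde m|\le\|\rho-\tilde\rho\|_{L^1}\lesssim\|w-\tilde w\|$. The bound for $c-\tilde c$ then follows from \eqref{mc}.
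\end{proof}

It follows that the mass of $\varepsilon w$, for $w\ne0$, takes every value in $(0,M_0]$ as $\varepsilon$ varies.

\begin{proposition}\label{cons}
The mass is conserved by smooth solutions of \eqref{main}, and also by those of $w_t=P_NJ(cw)$. A solution of \eqref{main} satisfies \eqref{mom}. If $M\le M_0$, the function $\beta=c_t/c$ obeys
\begin{equation}\label{beta}
\beta_x=-\frac{|\sin x|}{2A}\,c\,\big(w^2-(\R w)^2\big),\qquad |\beta|\lesssim M .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{mc} and \eqref{Ax}, $(\log(c/A))_x=\rho\cos^2\frac x2$. Differentiating $m_x=A\rho$ in $t$, we get $(cm_t/A)_x=c\rho_t$. Hence
\[
\frac cA\,m_t(x)=2\int_{-x}^xcw\,w_t\,dx',\qquad 0\le x\le\pi .
\]
At $x=\pi$ the right side vanishes for both equations, because $J$ and $P_NJ$ are skew-symmetric. If $w_t=J(cw)$, the part of the integrand containing $\R$ is odd. We obtain $m_t=Ac((\R w)^2-w^2)$ on $[0,\pi]$, which is \eqref{mom}. Since $(m/A)_t=m_t/A^2$, the formula for $\beta_x$ follows from \eqref{mc}. The bound follows from $\beta(t,\pi)=0$.
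\end{proof}

\subsection{Higher order estimates and global regularity}

\begin{lemma}\label{comm}
For real $w\in\D$ of mass $M\le M_0$, and $n\ge0$,
\[
\|J^{n+1}(cw)-cJ^{n+1}w\|\lesssim M\|w\|_n .
\]
\end{lemma}

\begin{proof}
The case $n=0$ follows from \eqref{even} and \eqref{b2}. Let $n\ge1$, and let $L\ge1$ be as in Lemma \ref{bern}. Differentiating \eqref{mc} and using \eqref{rho}, we find by induction on $l$ that
\[
\|m\|_{C^l}+\|c_x\|_{C^l}\lesssim ML^l,\qquad0\le l\le n .
\]
By \eqref{leib} and \eqref{div}, the commutator is a finite sum of terms $aJ^{n-l}w$ and $a\R J^{n-l}w$, with $0\le l\le n$ and $\|a\|_{L^\infty}\lesssim\|c_x\|_{C^l}$. H\"older's inequality gives $\|w\|_{n-l}\le L^{-l}\|w\|_n$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We solve the ordinary differential equation $w_t=P_NJ(cw)$ with data $P_Nw(0)$. Its mass $M_N$ is conserved and tends to $M$. For large $N$ the preceding estimates therefore apply, with $(1+M_0)/2$ in place of $M_0$, and the solution is global. By Lemma \ref{comm} and \eqref{even},
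\[
\Big|\frac d{dt}\|w\|_n^2\Big|=2|\langle J^{n+1}(cw),J^nw\rangle|\lesssim M_N\|w\|_n^2 .
\]
The time derivative $w_t$ is then bounded in every norm on compact time intervals, uniformly in $N$. By the Arzel\`a-Ascoli theorem, a subsequence converges in every norm, locally uniformly in $t$. By Proposition \ref{bounds}, the limit solves \eqref{main}. It satisfies \eqref{upper}, and the equation shows that it is smooth in $t$.

For two solutions, $(w-\tilde w)_t=J(c(w-\tilde w))+J((c-\tilde c)\tilde w)$. Hence
\begin{equation}\label{diff}
\Big|\frac d{dt}\|w-\tilde w\|^2\Big|\lesssim(1+\|\tilde w\|_1)\|w-\tilde w\|^2 ,
\end{equation}
which gives uniqueness and continuous dependence on the data.
\end{proof}

\subsection{Energy identities for linear waves}
From now on $w$ is a solution of mass $0<M\le M_0$, and $c$ is its metric function. With this $c$ we consider the linear equations
\begin{align}
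h_t&=J(ch),\label{L}\\
q_t&=cJq.\label{Ls}
\end{align}
The Galerkin argument above solves both uniquely in $\D$, forward and backward in time. We use only real solutions. The function $w$ solves \eqref{L}, and $q$ solves \eqref{Ls} if and only if $Jq$ solves \eqref{L}. Put
\[
E[h]=\int ch^2dx\approx\|h\|^2,\qquad F[q]=\int c^{-1}q^2dx\approx\|q\|^2 .
\]
The skew-symmetry of $J$ gives
\begin{equation}\label{ids}
\frac d{dt}E[h]=\int\beta\,ch^2dx,\qquad \frac d{dt}F[q]=-\int\beta\,c^{-1}q^2dx,\qquad\frac d{dt}\langle h,q\rangle=0 .
\end{equation}

\section{Null rays and wave packets}

\subsection{Estimate for the Jacobian}
A \emph{ray} is a real solution of $\dot\psi=c(t,\psi)$. Taken modulo $2\pi$, it describes a radial null geodesic which crosses the axis and is reflected at infinity. The initial position $p=\psi(0)$ is a null coordinate. We have $\frac d{dt}\log\partial_p\psi=c_x(t,\psi)$, and therefore
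\begin{equation}\label{jac}
e^{-CM|t|}\le\partial_p\psi\le e^{CM|t|},\qquad \frac d{dt}\log\frac{c(t,\psi)}{\partial_p\psi}=\beta(t,\psi).
\end{equation}
So $\beta$, which by \eqref{beta} is an integral of the energy flux, measures the compression of rays. By \eqref{ids}, it also measures the gain of energy of a wave concentrated on a ray. The rest of this section shows that such concentration persists.

\subsection{Estimate in a negative norm}
We write \eqref{L} and \eqref{Ls} together as
\begin{equation}\label{both}
\xi_t=cJ\xi-\iota c_x\xi,\qquad\iota\in\{0,1\}.
\end{equation}
The only quantitative information on the derivatives of $c$ used here is \eqref{b2}. The next lemma is a version, for our norms, of the multiplier property of functions of bounded variation; compare \cite{St}.

\begin{lemma}\label{mult}
For $|\sigma|\le\frac14$ we have $\|c_xf\|_\sigma\lesssim M\|f\|_\sigma$.
\end{lemma}

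\begin{proof}
Let $a$ be the convolution of $c_x$ with an even mollifier of width $\delta\le1$. By \eqref{b2},
\[
\|a\|_{L^\infty}\lesssim M,\qquad\|a\|_{C^1}\lesssim M\delta^{-1},\qquad\|c_x-a\|\lesssim M\delta^{1/2}.
\]
Let $f=\Delta_Nf$ and $N'\ge N$. By Lemma \ref{bern}, \eqref{leib} and \eqref{div},
\[
\|\Delta_{N'}(c_xf)\|\lesssim\|c_x-a\|\,\|f\|_{L^\infty}+\frac{\|J(af)\|}{N'}\lesssim M\Big((\delta N)^{1/2}+\frac{N+\delta^{-1}}{N'}\Big)\|f\| .
\]
Choose $\delta=N^{-1/3}N'^{-2/3}$. Then the operator $\Delta_{N'}c_x\Delta_N$ has norm $O(M(N/N')^{1/3})$ on $L^2$, and so has its adjoint $\Delta_Nc_x\Delta_{N'}$. Since $\frac14<\frac13$, Schur's test gives the result.
\end{proof}

\begin{lemma}\label{neg}
A solution of \eqref{both} satisfies $\|\xi(t)\|_\sigma\le e^{CM|t-t_0|}\|\xi(t_0)\|_\sigma$ for $\sigma=0$ and $\sigma=-\frac18$, and for all $t,t_0$.
\end{lemma}

\begin{proof}
The case $\sigma=0$ follows from \eqref{even}. For $\sigma=-\frac18$, by Lemma \ref{mult} it suffices to show that
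\begin{equation}\label{goal}
|\re\langle cJ\xi,\xi\rangle_{-1/8}|\lesssim M\|\xi\|_{-1/8}^2 .
\end{equation}
Since $\int_0^\infty\mu^{3/4}(j^2+\mu^2)^{-1}d\mu$ is a constant multiple of $|j|^{-1/4}$, we have
\[
\langle f,h\rangle_{-1/8}=C\int_0^\infty\mu^{3/4}\langle(J+\mu)^{-1}f,(J+\mu)^{-1}h\rangle\,d\mu .
\]
Put $\xi_\mu=(J+\mu)^{-1}\xi$. By \eqref{even},
\[
(J+\mu)^{-1}cJ\xi=cJ\xi_\mu+(J+\mu)^{-1}(c_xJ\xi_\mu).
\]
The first term satisfies $|\re\langle cJ\xi_\mu,\xi_\mu\rangle|\lesssim M\|\xi_\mu\|^2$. For the second we use $\|(J+\mu)^{-1}f\|\le\mu^{-3/4}\|f\|_{-1/4}$ and Lemma \ref{mult}:
\begin{align*}
\int_0^\infty\mu^{3/4}\|(J+\mu)^{-1}(c_xJ\xi_\mu)\|^2d\mu
&\lesssim M^2\sum_j|\langle\xi,e_j\rangle|^2\int_0^\infty\frac{\mu^{-3/4}|j|^{3/2}}{j^2+\mu^2}\,d\mu\\
&\lesssim M^2\|\xi\|_{-1/8}^2 .
\end{align*}
The Cauchy-Schwarz inequality now gives \eqref{goal}.
\end{proof}

\subsection{Localization along a ray}
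The function $e^{ix}$ records the position on $\T$, but its commutator with $J$ contains the reflection $\R$. This term has no factor $M$, so we cannot treat it as an error over times of order $M^{-1}$. We remove it exactly by setting
\[
S=e^{ix}+K,\qquad K=i(2J+i)^{-1}\R .
\]
The inverse exists because the spectrum of $J$ lies in $i\mathbb Z$, and $\|Kf\|_{\sigma+1}\lesssim\|f\|_\sigma$. Since $[J,K]=2JK=i\R-iK$, and by \eqref{rec},
\begin{equation}\label{S}
[J,S]=-iS,\qquad Se_j=b_je_{j+1}\quad(j\ge1).
\end{equation}
For $\xi\ne0$ and $p\in\mathbb R$, define
\[
d(\xi;p)=\frac{\|(e^{ix}-e^{ip})\xi\|+\|\xi\|_{-1/8}}{\|\xi\|}.
\]
This quantity is small when $\xi$ has high frequency and is concentrated near $p$.

\begin{proposition}\label{loc}
For any nonzero solution $\xi$ of \eqref{both}, any ray $\psi$, and all $t,t_0$,
\[
d(\xi(t);\psi(t))\lesssim e^{CM|t-t_0|}\,d(\xi(t_0);\psi(t_0)).
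\]
\end{proposition}

\begin{proof}
Let $U=(S-e^{i\psi})\xi$. It differs from $(e^{ix}-e^{i\psi})\xi$ by $K\xi$, and $\|K\xi\|\lesssim\|\xi\|_{-1/8}$. By \eqref{S}, $[S,cJ]=icS+[K,c]J$. Since $c$ commutes with $\R$, \eqref{even} gives $[K,c]=2(2J+i)^{-1}c_xK$. Therefore
\begin{align*}
U_t-cJU+\iota c_xU-icU={}&ie^{i\psi}\big(c-c(t,\psi)\big)\xi\\
&+2(2J+i)^{-1}c_xKJ\xi-\iota[K,c_x]\xi .
\end{align*}
By \eqref{b2}, $|c-c(t,\psi)|\lesssim M|e^{ix}-e^{i\psi}|$. So the first term on the right has norm $O(M\|U\|+M\|\xi\|_{-1/8})$. The operator $KJ$ is bounded for the norm $\|\cdot\|_{-1/8}$. By Lemma \ref{mult}, the other two terms thus have norm $O(M\|\xi\|_{-1/8})$.

We take the real part of the inner product with $U$. The term $icU$ drops out, and \eqref{even} gives
\[
\Big|\frac d{dt}\|U\|^2\Big|\lesssim M\big(\|U\|^2+\|\xi\|_{-1/8}^2\big).
\]
Gronwall's inequality and Lemma \ref{neg} bound the numerator of $d$ from above. Lemma \ref{neg} with $\sigma=0$ bounds the denominator from below.
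\end{proof}

\subsection{Construction of wave packets}
Fix once and for all a real $\chi\in C_c^\infty((\frac12,1))$ with $\chi\ne0$. For large $k$ and $p\in\mathbb R$, put
\[
Z_{k,p}=\sum_{j\ge1}\chi(j/k)e^{-ijp}e_j,\qquad f_{k,p}=\frac{\re Z_{k,p}}{\|\re Z_{k,p}\|}.
\]

\begin{lemma}\label{packet}
For $n\in\{-1,0,1\}$ we have $\|J^nf_{k,p}\|\approx k^n$ and $d(J^nf_{k,p};p)\lesssim k^{-1/8}$, uniformly in $p$.
\end{lemma}

\begin{proof}
Only the modes $k/2\le|j|\le k$ occur. This gives the first claim, and the bound for the negative norm in $d$. The function $Z=k^{-n}J^nZ_{k,p}$ has the same form as $Z_{k,p}$, with $(-iy)^n\chi(y)$ in place of $\chi(y)$. So $\|Z\|\approx k^{1/2}$. By \eqref{S} and $b_j=1+O(j^{-2})$, the function $(S-e^{ip})Z$ has $O(k)$ nonzero coefficients, each of size $O(k^{-1})$. Together with $\|KZ\|\lesssim k^{-1}\|Z\|$, this gives
\[
\|(e^{ix}-e^{ip})Z\|\lesssim k^{-1}\|Z\| .
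\]
Finally, $J$ is a real operator, $|\re Z|\le|Z|$, and $\|\re Z\|^2=\frac12\|Z\|^2$ because $Z\perp\bar Z$.
\end{proof}

\section{The energy moves to high frequencies}

\subsection{Two nearby rays}
Put
\[
T_*=\eta M^{-1}\log k,\qquad\omega=k^{-1/40}.
\]
Here $\eta\in(0,1)$ depends only on $M_0$. We choose it so small that, on $[0,T_*]$, the exponential factors in \eqref{jac}, in Proposition \ref{loc}, and in \eqref{upper} for $n\le3$ are at most $k^{1/200}$. We always assume that $k$ is large in terms of $M_0$. An error $O(M\omega)$ then has bounded integral over $[0,T_*]$.

Let $\psi_1,\psi_2$ be the rays starting at $p_1=k^{-1/32}$ and $p_2=0$, and put
\[
I_i(t)=[\psi_i(t)-k^{-1/16},\psi_i(t)+k^{-1/16}].
\]
By \eqref{jac}, on $[0,T_*]$,
\[
k^{-1/32-1/200}\le\psi_1-\psi_2\le k^{-1/32+1/200}.
\]
Hence $I_2$ lies strictly to the left of $I_1$, and the smallest interval $I$ containing both has length at most $\omega$. We also view these intervals as arcs of $\T$.

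We say that a solution $\xi$ of \eqref{both} \emph{follows} $\psi_i$ if
\[
\|\xi(t)\|_{L^2(\T\setminus I_i(t))}\le\omega\|\xi(t)\|\qquad\text{for }0\le t\le T_* .
\]
Since $\frac18-\frac1{200}-\frac1{16}>\frac1{40}$, Proposition \ref{loc} shows that
\begin{equation}\label{follow}
d(\xi(t_0);\psi_i(t_0))\lesssim k^{-1/8}\ \text{ for some }t_0\in[0,T_*]\quad\Longrightarrow\quad\xi\text{ follows }\psi_i .
\end{equation}
If a solution $h\ne0$ of \eqref{L} follows $\psi_i$, let $\nu_h$ be the probability measure on $I_i$ proportional to $ch^2dx$. For a solution $q\neq 0$ of \eqref{Ls}, define $\nu_q$ in the same way from $c^{-1}q^2dx$. By \eqref{ids} and $|\beta|\lesssim M$,
\begin{equation}\label{logs}
\begin{aligned}
\frac d{dt}\log E[h]&=\int\beta\,d\nu_h+O(M\omega),\\
\frac d{dt}\log F[q]&=-\int\beta\,d\nu_q+O(M\omega).
\end{aligned}
\end{equation}

\subsection{Monotonicity across the packets}
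The next lemma says that, up to a small error, $\beta$ decreases from the back of $I$ to its front. This holds whether the packets move outward or inward. Put $\gamma=2/(1-M_0)$.

\begin{lemma}\label{mono}
Let $w=h_1+h_2$, where $h_i$ solves \eqref{L} and follows $\psi_i$. Put $E_i=E[h_i]$ and $\nu=E_1\nu_{h_1}+E_2\nu_{h_2}$. We allow $h_2=0$, in which case the second term is omitted. Then on $[0,T_*]$ we have $E_1+E_2\approx M$, and for $x\le x'$ in $I$,
\begin{equation}\label{key}
\tfrac12|\sin\psi_1|\,\nu([x,x'])-CM\omega\le\beta(x)-\beta(x')\le\tfrac\gamma4|\sin\psi_1|\,\nu([x,x'])+CM\omega .
\end{equation}
Moreover, there is $\alpha>0$, depending only on $M_0$, such that
\begin{equation}\label{alpha}
\frac14\int_0^{T_*}|\sin\psi_1|\,(E_1+E_2)\,dt\ge2\alpha\log k-C .
\end{equation}
\end{lemma}

\begin{proof}
The arcs $I_1$ and $I_2$ are disjoint, so $\int|h_1h_2|\le2\omega\|h_1\|\|h_2\|$. Hence $E_1+E_2\approx\|w\|^2\approx M$, and the measure $cw^2dx-\nu$ has total variation $O(M\omega)$.

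We integrate \eqref{beta} over $y\in[x,x']$, and first consider the term with $\R w$. If $-y\in I$ modulo $2\pi$, then $2y$ is within $\omega$ of $2\pi\mathbb Z$, so $|\sin y|\le\omega$. For the other $y$, this term involves $w$ only outside $I$. Its total contribution is therefore $O(M\omega)$. In the remaining term we use $|\sin y|=|\sin\psi_1|+O(\omega)$ and $1\le A^{-1}\le\gamma/2$. This proves \eqref{key}.

Since $1-M_0\le\dot\psi_1\le1$, we have
\[
\int_0^{T_*}|\sin\psi_1|\,dt\ge\int_{\psi_1(0)}^{\psi_1(T_*)}|\sin y|\,dy\ge\frac2\pi(1-M_0)T_*-2 .
\]
Together with $E_1+E_2\gtrsim M$, this gives \eqref{alpha}.
\end{proof}

\subsection{Exchange of energy}
We now show that the trailing packet takes the energy of the leading one, and that its $\|\cdot\|_{-1}$ norm falls as its energy grows.

\begin{proposition}\label{exch}
In the setting of Lemma \ref{mono}, suppose that $h_1,h_2\ne0$ and that $q=J^{-1}h_2$ also follows $\psi_2$. Put $Y=E_2/E_1$ and $F=F[q]$. Then
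\begin{gather}
Y(T_*)\gtrsim k^{2\alpha}Y(0),\label{Y}\\
E_2(t)F(t)\lesssim(1+Y(t))^\gamma E_2(0)F(0),\qquad0\le t\le T_* .\label{EF}
\end{gather}
\end{proposition}

\begin{proof}
The probability measures $\nu_{h_1},\nu_{h_2}$ have no atoms, and $I_2$ lies to the left of $I_1$. Therefore
\[
\iint\nu([x,x'])\,d\nu_{h_2}(x)\,d\nu_{h_1}(x')=\tfrac12(E_1+E_2).
\]
By \eqref{logs} and the lower bound in \eqref{key},
\begin{equation}\label{rate}
\begin{aligned}
\frac d{dt}\log Y&=\iint\big(\beta(x)-\beta(x')\big)\,d\nu_{h_2}(x)\,d\nu_{h_1}(x')+O(M\omega)\\
&\ge\tfrac14|\sin\psi_1|\,(E_1+E_2)-CM\omega .
\end{aligned}
\end{equation}
With \eqref{alpha}, this proves \eqref{Y}. Multiplying \eqref{rate} by $Y/(1+Y)=E_2/(E_1+E_2)$, we also get
\[
\frac d{dt}\log(1+Y)\ge\tfrac14|\sin\psi_1|\,E_2-CM\omega .
\]
Both $\nu_{h_2}$ and $\nu_q$ are carried by $I_2$, and $\nu(I_2)=E_2$. So \eqref{logs} and \eqref{key} give
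\[
\frac d{dt}\log(E_2F)\le\tfrac\gamma4|\sin\psi_1|\,E_2+CM\omega\le\gamma\frac d{dt}\log(1+Y)+CM\omega .
\]
Integration yields \eqref{EF}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Set
\[
W_k=f_{k,p_1}+k^{-\alpha/2}f_{k,p_2},\qquad\kappa=\frac\alpha{\gamma+3}.
\]
Let $w$ be a solution as in the theorem. Let $h_2$ solve \eqref{L} with $h_2(0)=\varepsilon k^{-\alpha/2}f_{k,p_2}$, and put $h_1=w-h_2$. Then $\|\varepsilon^{-1}h_1(0)-f_{k,p_1}\|\le k^{-1/8}$. By Lemma \ref{packet} and \eqref{follow}, $h_1$ follows $\psi_1$, while $h_2$ and $J^{-1}h_2$ follow $\psi_2$. Since $\varepsilon^2\approx M$,
\[
Y(0)\approx k^{-\alpha},\qquad E_2(0)F(0)\approx M^2k^{-2\alpha-2}.
\]
By \eqref{Y}, $Y(T_*)\gtrsim k^\alpha$. As $2\kappa<\alpha$, there is $T\in(0,T_*)$ with $Y(T)=k^{2\kappa}$. At that time $E_2\approx M$ and $E_1\lesssim Mk^{-2\kappa}$, and \eqref{EF} gives
\[
\|h_2(T)\|_{-1}^2\approx F(T)\lesssim Mk^{2\gamma\kappa-2\alpha-2}.
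\]
Consequently,
\[
\|P_{k^{1+\kappa}}w(T)\|^2\le2\|h_1(T)\|^2+2k^{2+2\kappa}\|h_2(T)\|_{-1}^2\lesssim M(k^{-2\kappa}+k^{-4\kappa}).
\]
Since $\|w(T)\|^2\ge M$, this implies \eqref{cascade} for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Choose $a$ with $s'-1<a<(1+\kappa)(s-1)$, and take $w(0)=k^{-a}W_k$. Then $M_k\approx k^{-2a}$, and $\|w(0)\|_{s'-1}\le2k^{s'-1-a}\to0$. Let $t_k$ be the time given by Theorem \ref{thmB}. It satisfies the stated bound, because $\log M_k^{-1}\ge(s-1)\log k$ for large $k$. By \eqref{cascade},
\[
\|w(t_k)\|_{s-1}\gtrsim k^{(1+\kappa)(s-1)-a}\to\infty .\qedhere
\]
\end{proof}

\section{The curvature becomes large on the axis}

Theorem \ref{thmB} does not show that the amplified wave focuses when it crosses the axis. To arrange this, we choose the trailing wave by duality. The dual equation depends on the solution, so we close the argument with a fixed point. We begin with a property of the linearized flow.

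\begin{lemma}\label{focus}
Let $v\in\D$ be real, and write $e^{\tau J}v=|\sin x|^{1/2}u^\flat(\tau,x)$. For all large $\lambda$ and all $p$,
\[
\sup_{0\le\tau\le2\pi}|u^\flat(\tau,0)|\gtrsim\lambda\,|\langle v,f_{\lambda,p}\rangle| .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{modes}, $u^\flat(\tau,0)=\frac12\sum_j|j|^{1/2}\langle v,e_j\rangle e^{-ij\tau}$. Let
\[
G(\tau)=\sum_{j\ge1}(j/\lambda)^{-1/2}\chi(j/\lambda)e^{ij(\tau+p)} .
\]
By Poisson summation, $\|G\|_{L^1(0,2\pi)}\lesssim1$. We have
\[
\int_0^{2\pi}u^\flat(\tau,0)G(\tau)\,d\tau=\pi\lambda^{1/2}\langle v,Z_{\lambda,p}\rangle .
\]
It remains to take real parts and use $\|\re Z_{\lambda,p}\|\approx\lambda^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
We keep the notation of Section 5, and put
\[
\lambda=k^3,\qquad\varepsilon=k^{1/8-\alpha/2}\lambda^{-1},\qquad s_0=2+\frac\alpha{12}.
\]
Let $\mathcal B$ be the finite dimensional ball of real functions $v=P_\lambda v$ with $\|v\|\le1$. For $v\in\mathcal B$, let $w$ be the solution with data
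\[
w(0)=\varepsilon\big(f_{k,p_1}+k^{-1/8}v\big).
\]
Its mass is $M\approx\varepsilon^2$. Uniformly in $v$,
\[
\|w(0)\|_{s_0-1}\le2\varepsilon k^{-1/8}\lambda^{s_0-1}=2k^{-\alpha/4}\to0 .
\]

\emph{Step 1: compression along $\psi_2$.} By Lemma \ref{packet} and \eqref{follow}, $w$ follows $\psi_1$. We apply Lemma \ref{mono} with $h_1=w$ and $h_2=0$. Then $\nu(I_2)=0$, so
\begin{equation}\label{const}
\beta(t,x)=\beta(t,\psi_2)+O(M\omega)\qquad\text{for }x\in I_2 .
\end{equation}
Next we take $x=\psi_2$ in \eqref{key} and integrate in $x'$ against $\nu_w$. With \eqref{logs}, this gives
\[
\beta(t,\psi_2)\ge\frac d{dt}\log E_1+\tfrac14|\sin\psi_1|\,E_1-CM\omega .
\]
Since $E_1\approx M$ at all times, \eqref{alpha} implies
\[
B:=\exp\int_0^{T_*}\beta(t,\psi_2(t))\,dt\gtrsim k^{2\alpha}.
\]

\emph{Step 2: the dual wave.} Let $q$ solve \eqref{Ls} with $q(T_*)=f_{\lambda,\psi_2(T_*)}$. Then $Jq$ solves \eqref{L}. By Lemma \ref{packet} and \eqref{follow}, both $q$ and $Jq$ follow $\psi_2$. From \eqref{logs} and \eqref{const},
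\[
\|q(0)\|^2\approx B,\qquad\|Jq(0)\|^2\approx\lambda^2B^{-1}.
\]
Hence $\|q(0)-P_\lambda q(0)\|\lesssim B^{-1/2}$, and so
\begin{equation}\label{big}
\|P_\lambda q(0)\|\ge\tfrac12\|q(0)\|\gtrsim k^\alpha .
\end{equation}
Proposition \ref{loc} gives $\|q(0)\|_{-1/8}\lesssim k^{1/200}\lambda^{-1/8}\|q(0)\|$. Therefore
\begin{equation}\label{small}
|\langle f_{k,p_1},q(0)\rangle|\le k^{1/8}\|q(0)\|_{-1/8}\lesssim k^{-1/4+1/200}\|q(0)\| .
\end{equation}

\emph{Step 3: the fixed point.} By \eqref{diff} and Proposition \ref{bounds}, the numbers $M$ and $T_*$ depend continuously on $v$. So does $c$, in $C^1(\T)$ and locally uniformly in time, and hence so does $\psi_2(T_*)$. The difference of two dual waves $q,\tilde q$ solves \eqref{Ls} with the source $(c-\tilde c)J\tilde q$. So $q(0)$ depends continuously on $v$ in $L^2$. By \eqref{big}, the map
\[
v\mapsto\frac{P_\lambda q(0)}{\|P_\lambda q(0)\|}
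\]
is well defined and continuous from $\mathcal B$ to itself. Brouwer's theorem provides a fixed point, and from now on $v$ is that point. By the last identity in \eqref{ids}, and by \eqref{big} and \eqref{small},
\[
\langle w(T_*),q(T_*)\rangle=\varepsilon\langle f_{k,p_1},q(0)\rangle+\varepsilon k^{-1/8}\|P_\lambda q(0)\|\gtrsim\varepsilon k^{\alpha-1/8}=\lambda^{-1}k^{\alpha/2}.
\]

\emph{Step 4: focusing.} We apply Lemma \ref{focus} to $w(T_*)$ and obtain $\sup_\tau|u^\flat(\tau,0)|\gtrsim k^{\alpha/2}$. It remains to compare $u^\flat$ with the true solution, which satisfies $w_t=Jw+J((c-1)w)$. For $n\le2$ and $0\le t\le T_*+2\pi$, Lemma \ref{comm}, \eqref{b1} and \eqref{upper} give
\[
\|J((c-1)w)\|_n\lesssim M\|w\|_{n+1}\lesssim k^{1/200}\varepsilon^3\lambda^{n+1}.
\]
By Duhamel's formula and \eqref{sup}, for $0\le\tau\le2\pi$,
\[
|u(T_*+\tau,0)-u^\flat(\tau,0)|\lesssim k^{1/200}\varepsilon^3\lambda^2\le k^{-2}.
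\]
Thus $\sup_{t\ge0}|u(t,0)|\gtrsim k^{\alpha/2}$, and \eqref{scal} gives $\sup_{t\ge0}|R_g(t,0)|\gtrsim k^\alpha\to\infty$.
\end{proof}

\end{document}
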